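# The minimal number of smooth polynomial and rational generators on a compact manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed smooth $m$-manifold. We prove that a generic smooth map $M\to\mathbb C^{m+1}$ is a polynomially convex embedding whose components generate $C(M)$, and even $W^{1,p}(M)$ for all $p<\infty$. For $m\ge3$ we also prove that $C(M)$ is rationally generated by $m$ smooth functions. Both numbers are optimal for every $M$.

## 1. Introduction

Throughout, $M$ is a compact connected smooth manifold without boundary, of dimension $m\geq1$. Function spaces are complex. For $f=(f_1,\dots,f_n)$, we write $\mathbb C[f]$ for the algebra of holomorphic polynomials in the $f_j$.

Following Gupta and Shafikov [GS1], $C^k(M)$ has *$n$-polynomial density* if $\mathbb C[f]$ is dense in it for some $f\in C^\infty(M,\mathbb C^n)$. It has *$n$-rational density* if the same holds for the functions $R\circ f$, where $R$ is rational without poles on $f(M)$.

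### Previous results

The main theorem of [GS1] treats $k\ge1$. For $n>m$, both kinds of density are equivalent to the existence of a totally real embedding $M\to\mathbb C^n$. For $n=m$, rational density is equivalent to the existence of a Lagrangian embedding. The optimal number of generators valid for all $M$ of dimension $m\ge2$ is then $\lfloor 3m/2\rfloor$.

The case $k=0$ is posed as the final question of [GS1]. For topological reasons, polynomial density of $C(M)$ requires $n\ge m+1$, and rational density requires $n\ge m$; see [GS1, Corollary 1.2] and [St, §2.3]. Relatedly, Izzo and Stout [IS, Question 4] asked for the least $n$ such that every $M$ has a smooth polynomially convex embedding in $\mathbb C^n$. The best results I know are the following.

* Vodovoz and Zaidenberg [VZ] found $m+1$ *continuous* polynomial generators.
* For smooth generators and smooth polynomially convex embeddings, Gupta and Shafikov [GS2] obtained $n=\lfloor5m/4\rfloor$ for $m\ge4$. Arosio, Samuelsson Kalm and Wold [ASW] obtained $n=m+1$ for $m\le11$, and $n=\lfloor5m/4\rfloor-1$ for $m\ge12$. They state as open whether $m+1$ smooth generators always suffice.
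* $m$-rational density of $C(M)$ is known when $M$ has a Lagrangian embedding in $\mathbb C^m$, for surfaces other than $S^2$ and $\mathbb{RP}^2$ [SS], and for products of these. It is left open for general three-manifolds in [GS1, §6].

### New results

**Theorem A.** *Let $n\ge m+1$. The smooth embeddings $f:M\to\mathbb C^n$ such that $\mathbb C[f]$ is dense in $W^{1,p}(M)$ for every $1\le p<\infty$ form a dense $G_\delta$ subset of $C^\infty(M,\mathbb C^n)$. For every such $f$, the algebra $\mathbb C[f]$ is dense in $C(M)$, and $f(M)$ is polynomially convex.*

**Theorem B.** *Let $m\ge3$. There is a smooth injective map $F:M\to\mathbb C^m$ such that $F(M)$ is rationally convex and every continuous function on $F(M)$ is a uniform limit of rational functions without poles on $F(M)$.*

The map in Theorem B is not asserted to be an immersion. Together with the lower bounds, these theorems give the missing case $k=0$ of the main theorem of [GS1].

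**Corollary.** *$C(M)$ has $n$-polynomial density if and only if $n\ge m+1$. If $M$ is neither $S^2$ nor $\mathbb{RP}^2$, then $C(M)$ has $n$-rational density if and only if $n\ge m$.*

The rational statement is classical for $m=1$ and is due to [SS] for $m=2$. I do not decide whether $C(S^2)$ and $C(\mathbb{RP}^2)$ have $2$-rational density.

Theorem A answers the Izzo–Stout question in every dimension. It also shows that the obstruction of [GS1] disappears just below $C^1$. For example, $(\mathbb{CP}^2)^t$ needs $6t$ generators for $C^1$ approximation [GS1]. By Theorem A and the Sobolev embedding theorem, $4t+1$ suffice to approximate smooth functions in every Hölder norm $C^\alpha$ with $\alpha<1$.

The two proofs are independent. We use the following standard facts [St].

* If $f:X\to\mathbb C^n$ is continuous on a compact space and $\mathbb C[f]$ is dense in $C(X)$, then $f$ is injective and $f(X)$ is polynomially convex.
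* (Oka–Weil.) A function holomorphic near a polynomially convex compact set is a uniform limit of polynomials on that set. The same holds for rationally convex sets and rational functions.

## 2. Proof of Theorem A

The proof is algebraic and needs no analysis of CR singularities.

For a polynomial map $f$ on $\mathbb C^N$, put $\bar f(z)=\overline{f(\bar z)}$. Call an algebraic subset of $\mathbb C^N$ *symmetric* if it is invariant under conjugation. Fix a symmetric algebraic set $V\subset\mathbb C^N$ of dimension at most $m$, and integers $n,d\ge m+1$. Let $\mathcal P_d$ be the vector space of polynomial maps $\mathbb C^N\to\mathbb C^n$ of degree at most $d$.

An *$(f,g)$-chain* is a sequence $x_0,\dots,x_{m+1}\in V$ with $x_i\ne x_{i+1}$ for all $i$, such that
$$f(x_i)=f(x_{i+1})\ \text{ for even } i,\qquad g(x_i)=g(x_{i+1})\ \text{ for odd } i.$$
For $g=\bar f$, this alternation is analogous to that of the two Moser–Webster involutions [MW].

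**Lemma 1.** *For all $f\in\mathcal P_d$ outside a proper real algebraic subset:*

*(a) $f|_V$ is a finite morphism;*

*(b) there is no $(f,\bar f)$-chain.*

*Proof.* (a) The projective closure $V^*$ of $V$ meets the hyperplane at infinity in dimension at most $m-1$. For $f$ in a nonempty Zariski open set, the degree $d$ parts of the $f_j$ have no common zero on this intersection. Then $z_0^d$ and the homogenized $f_j$ have no common zero on $V^*$, so they define a finite morphism $V^*\to\mathbb{CP}^n$. Its restriction over $\mathbb C^n$ is $f|_V$.

(b) First let $f$ and $g$ vary independently. View a chain as a walk whose edges are labelled alternately by $f$ and $g$. If its points are distinct, it is a path with $v=m+2$ vertices and $e=m+1$ edges. Otherwise a shortest repetition $x_i=x_j$ gives a cycle with $v=e=j-i\ge2$, in which both labels occur. In either case the $v$ vertices are distinct, the edges with each label form a forest, and
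$$vm<en.$$
For the path, this inequality follows from $m(m+2)<(m+1)^2$.

Fix one of these finitely many labelled graphs, and place its vertices at distinct points of $V$. Polynomials of degree at most $d$ take arbitrary values at $v\le d+1$ distinct points. Since each label forms a forest, the edge equations impose exactly $en$ independent linear conditions on $(f,g)$. The placements form a variety of dimension at most $vm<en$.

Hence the pairs admitting a chain lie in the zero set of a nonzero polynomial $\Delta$ on $\mathcal P_d\times\mathcal P_d$. The set of pairs $(f,\bar f)$ is a real form of this vector space, so $\Delta(f,\bar f)$ is not identically zero. ∎

Fix $f$ satisfying (a) and (b). Write $I(W)\subset\mathbb C[z]$ for the ideal of an algebraic set $W$.

**Lemma 2.** *For every nonempty symmetric algebraic set $W\subset V$, there is a polynomial $q\notin I(W)$ such that*
$$q\,\mathbb C[z]\subset\mathbb C[f]+I(W).$$

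*Proof.* Both $f$ and $\bar f$ are finite on $W$. So there is a symmetric algebraic set $E_0\subset W$ with $\dim E_0<\dim W$, outside which $W$ is smooth and $f|_W$ is an immersion. If $W$ is finite, take $E_0=\emptyset$.

We claim that some $x\in W\setminus E_0$ is the only point in its fibre of $f|_W$. Suppose not. Then every point of $W\setminus E_0$ has an *$f$-partner*, meaning a different point of $W$ with the same value of $f$. By conjugation, it also has an $\bar f$-partner. Put
$$E_{k+1}=W\cap\big(f^{-1}(f(E_k))\cup\bar f^{-1}(\bar f(E_k))\big)\supset E_k.$$
By finiteness, every $E_k$ is algebraic of dimension less than $\dim W$. A partner of a point outside $E_{k+1}$ lies outside $E_k$. Starting at a point of $W\setminus E_{m+1}$ and taking partners alternately, we obtain an $(f,\bar f)$-chain. This contradicts (b) and proves the claim.

Take such an $x$ and put $y=f(x)$. Through $f$, the ring $\mathcal B=\mathbb C[z]/I(W)$ is a finitely generated module over $\mathcal R=\mathbb C[w_1,\dots,w_n]$. Let $\mathcal A\subset\mathcal B$ be the image of $\mathcal R$, and let $\mathfrak m\subset\mathcal R$ be the ideal of $y$.

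The fibre over $y$ is the single point $x$, and it is reduced because $f|_W$ is an immersion at $x$. Thus $\mathcal B/\mathfrak m\mathcal B=\mathbb C$, and therefore $\mathfrak m(\mathcal B/\mathcal A)=\mathcal B/\mathcal A$. By Nakayama's lemma, some $P\in\mathcal R$ with $P(y)=1$ annihilates $\mathcal B/\mathcal A$. Take $q=P\circ f$. ∎

**Lemma 3.** *Let $M\subset\mathbb R^N$ be a compact smooth submanifold, $J\subset\mathbb C[z]$ an ideal, and $S$ the zero set of $J$ in $M$. For $1\le p<\infty$, every polynomial $g$ vanishing on $S$ lies in the $W^{1,p}(M)$-closure of $J$.*

*Proof.* Choose a smooth $\kappa:\mathbb C\to[0,1]$ that vanishes near $0$ and equals $1$ outside the unit disc. The function $g_\varepsilon=\kappa(g/\varepsilon)g$ vanishes near $S$, and on $M$ we have
$$|g-g_\varepsilon|\le\varepsilon,\qquad |d(g-g_\varepsilon)|\le C|dg|\,\mathbf 1_{\{|g|\le\varepsilon\}}.$$
Since $dg=0$ almost everywhere on $\{g=0\}$, it follows that $g_\varepsilon\to g$ in $W^{1,p}(M)$.

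Let $h_1,\dots,h_r$ generate $J$. Then $h=\sum h_i\bar h_i$ belongs to $J$ and is positive on $M\setminus S$. The function $g_\varepsilon/h$, extended by zero, is smooth on $M$. It is therefore a $C^1$ limit of polynomials $Q_j$. Then $hQ_j\in J$ and $hQ_j\to g_\varepsilon$ in $C^1(M)$. ∎

**Proposition 4.** *If $M\subset V\cap\mathbb R^N$ is a compact smooth submanifold and $f$ satisfies (a) and (b), then $\mathbb C[f]$ is dense in $W^{1,p}(M)$ for $1\le p<\infty$.*

*Proof.* Put $W_0=V$. As long as $W_k\neq\emptyset$, take $q_k$ from Lemma 2 for $W_k$ and set
$$W_{k+1}=W_k\cap\{q_k=\bar q_k=0\}.$$
These symmetric algebraic sets decrease strictly, so some $W_s$ is empty.

Let $A$ be the closure of $\mathbb C[f]$ in $W^{1,p}(M)$. We show by induction that $I(W_k)|_M\subset A$. This is trivial for $k=0$.

If it holds for $k$, then by Lemma 2 the space $A$ contains the restriction of the ideal $J=(q_k)+I(W_k)$. The polynomials $q_k$ and $\bar q_k$ have the same real zeros, so the zero set of $J$ in $M$ is $M\cap W_{k+1}$. Lemma 3 now gives $I(W_{k+1})|_M\subset A$.

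Taking $k=s$ shows that $A$ contains all polynomials, and these are dense. ∎

*Proof of Theorem A.* By the Nash–Tognoli theorem [BCR, Chapter 14], we may assume that $M$ is a nonsingular real algebraic subset of some $\mathbb R^N$. Its complex Zariski closure $V$ is symmetric and has dimension $m$.

Polynomial maps are dense in $C^\infty(M,\mathbb C^n)$. Embeddings form an open dense subset, because $2n\geq2m+1$. By Lemma 1 and Proposition 4, the embeddings described in the theorem are therefore dense.

For $u\in C^\infty(M)$ and positive integers $p,k$, the set
$$\{f:\ \|u-P\circ f\|_{W^{1,p}}<1/k\ \text{ for some polynomial }P\}$$
is open. Intersecting over $p$, $k$ and a countable dense set of functions $u$ gives the $G_\delta$ property.

Finally, for $p>m$, the space $W^{1,p}(M)$ embeds continuously and densely in $C(M)$. This gives the last assertion. ∎

## 3. Proof of Theorem B

Let $m\ge3$. We first embed a neighbourhood of the $(m-1)$-skeleton of $M$ as a polynomially convex set in $\mathbb C^m$. We then complete each top cell by a Lagrangian disc with one conical point, and show that the resulting set is rationally convex. The use of Lagrangian caps to obtain rational convexity goes back to Cieliebak and Eliashberg [CE1], who treated domains.

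Fix the barycentric subdivision of a smooth triangulation of $M$. Its vertices $v$ have colours $c(v)\in\{0,\dots,m\}$, and the vertices of each simplex have distinct colours. Let $\lambda_v:M\to[0,1]$ be the barycentric coordinates, and let $K$ be the $(m-1)$-skeleton.

We use the convention $d^cu=-du\circ J$, where $J$ is multiplication by $i$. Thus $d^c\operatorname{Re}h=d\operatorname{Im}h$ for holomorphic $h$.

### Step 1. A neighbourhood of the skeleton

**Lemma 5.** *There are a map $G:M\to\mathbb C^m$ and a compact neighbourhood $\mathcal N$ of $K$ such that:*

* *$G$ is a smooth function of the coordinates $(\lambda_v)$;*
* *$G$ is a totally real immersion on each closed simplex;*
* *$\mathbb C[G]$ is dense in $C(\mathcal N)$.*

*Proof.* Let $S=\{re^{i\alpha}:r\ge0,\ |\alpha|\le\theta\}$. Choose $\theta\in(0,\pi/4)$ so small that
$$\operatorname{Re}e^{-\zeta}\ge-\frac1{2m}\qquad(\zeta\in S).\tag{1}$$
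This is possible because $\operatorname{Re}e^{-\zeta}<0$ forces $\operatorname{Re}\zeta\ge\frac\pi2\cot\theta$.

For a large integer $q$, choose distinct $q$-th roots of unity $\zeta_v\in S$, one for each vertex. Define $\iota=(\iota_0,\dots,\iota_m):M\to\mathbb C^{m+1}$ by
$$a_v=\frac{\lambda_v}{(\sum_w\lambda_w^q)^{1/q}},\qquad \iota_j=\sum_{c(v)=j}a_v\zeta_v.$$
At each point, at most one term of $\iota_j$ is nonzero. Hence $\iota$ is injective, is a totally real embedding on each closed simplex, and takes values in
$$Z=\{z_0^q+\dots+z_m^q=1\}.$$
(The image lies in Pham's join of roots of unity in $Z$ [Ph].)

Each $\iota_j$ takes values in the tree $\bigcup_v[0,\zeta_v]$. By Lavrentiev's theorem, $\overline{\iota_j}$ is a uniform limit of polynomials in $\iota_j$. By the Stone–Weierstrass theorem, $\mathbb C[\iota]$ is dense in $C(M)$.

Put $\pi(z)=(z_1-z_0,\dots,z_m-z_0)$ and $G=\pi\circ\iota$. The sum
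$$\sum_j\iota_j^{q-1}=\sum_va_v^{q-1}\overline{\zeta_v}$$
has positive real part. So $\ker\pi=\mathbb C(1,\dots,1)$ is transverse to $Z$ along $\iota(M)$, and $\pi|_Z$ is locally biholomorphic there. This proves the first two assertions.

Let $A$ be the closure of $\mathbb C[G]$ in $C(K)$. Write $G_j=\iota_j-\iota_0$ for $0\le j\le m$. For $t\ge0$, put
$$g_t=\sum_{j=0}^me^{-tG_j}=e^{t\iota_0}\sum_{j=0}^me^{-t\iota_j}\in A.$$
At every point of $K$, some $\iota_j$ vanishes. By (1), $\operatorname{Re}\sum_je^{-t\iota_j}\ge1/2$ on $K$. Thus $t\mapsto1/g_t$ is a continuous path in $C(K)$.

The set of $t$ for which $1/g_t\in A$ contains $0$. It is closed because $A$ is closed, and open because the invertible elements of $A$ form an open set. Hence it is all of $[0,\infty)$. It follows that $A$ contains
$$-\frac1{g_t}\sum_jG_je^{-tG_j}=\iota_0-\frac{\sum_j\iota_je^{-t\iota_j}}{\sum_je^{-t\iota_j}}.$$
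Since $|\zeta e^{-t\zeta}|\le1/(t\cos\theta)$ on $S$, this function converges uniformly to $\iota_0$ as $t\to\infty$. So every $\iota_j$ lies in $A$, and $A=C(K)$.

In particular, $G(K)$ is polynomially convex and $\pi$ is injective on $\iota(K)$. Therefore $\pi$ is biholomorphic on a neighbourhood $U$ of $\iota(K)$ in $Z$. Choose a compact polynomially convex neighbourhood $Q\subset\pi(U)$ of $G(K)$, and put
$$\mathcal N=\iota^{-1}\big((\pi|_U)^{-1}(Q)\big).$$
On $\mathcal N$ we have $\iota=(\pi|_U)^{-1}\circ G$. By Oka–Weil, each $\iota_j|_{\mathcal N}$ is a uniform limit of polynomials in $G$. This proves the third assertion. ∎

### Step 2. Removing double points

**Lemma 6.** *The map $G$ can be changed on a compact subset of $M\setminus K$ so that it is injective on $M$ and is a smooth embedding on $M\setminus K$.*

*Proof.* We follow the classical method of van Kampen and Whitney. The map $G$ is injective on $\mathcal N$, and $m+(m-1)<2m$. After a small generic perturbation with compact support in $M\setminus K$, we may therefore assume that $G$ immerses $M\setminus K$ in $\Omega=\mathbb C^m\setminus G(K)$, and that its only self-intersections are finitely many transverse double points. Since $G(K)$ has codimension $m+1$, the set $\Omega$ is simply connected.

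Orient the open $m$-simplices arbitrarily. Using a spanning tree of the dual graph, order them as $\sigma_1,\dots,\sigma_r$ so that each $\sigma_i$ with $i<r$ shares an $(m-1)$-face with some $\sigma_{j(i)}$, where $j(i)>i$.

Take a small $(m+1)$-disc transverse to the image of this face at an interior point. Its boundary is an $m$-sphere $S_i\subset\Omega$. It meets $G(M)$ in exactly two points, transversely: one on $G(\sigma_i)$ and one on $G(\sigma_{j(i)})$.

For $k>i$, form the connected sum of $G|_{\sigma_k}$ with $S_i$ along a thin tube that otherwise misses $G(M)$. This changes the intersection number $G(\sigma_k)\cdot G(\sigma_i)$ by $\pm1$. Either sign can be obtained, by the choice of orientation of $S_i$. The only other new intersection involves $\sigma_k$ and $\sigma_{j(i)}$, whose indices both exceed $i$. Proceeding through $i=1,\dots,r-1$, we can thus make the intersection numbers of all pairs of distinct cells zero.

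By inserting local double points, we also make the Whitney self-intersection number of each cell zero. Since $m\ge3$ and $\Omega$ is simply connected, the Whitney trick [Wh] removes all double points in pairs. The interiors of the Whitney discs can be chosen to miss $G(M)$, because $m+2<2m$. All these changes have compact support in $M\setminus K$. ∎

Identify each open $m$-simplex with $\mathbb R^m$, with coordinate $y$, and put $|y|=\infty$ on $K$. After rescaling $y$, the set $\{|y|\ge1\}$ lies in $\mathcal N$, and $G$ has not been changed on it. Put
$$B'=G(\{|y|\ge2\}),\qquad B=G(\{|y|\ge3\}).$$
By Lemma 5, polynomials are dense in $C(B')$ and in $C(B)$. Both sets are polynomially convex.

### Step 3. A plurisubharmonic potential

**Lemma 7.** *There is a smooth plurisubharmonic function $\varphi\ge0$ on $\mathbb C^m$ such that:*

* *$\varphi^{-1}(0)=B$, and $\varphi$ is strictly plurisubharmonic off $B$;*
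* *$d^c\varphi$ pulls back to zero on $B'\setminus B$;*
* *$\varphi-|z|^2$ is constant outside a ball.*

*Proof.* The collar $C=G(\{1<|y|<5\})$ is a totally real $m$-manifold. Extend the function $3-|y|$ from $C$ to a smooth function $\tau$ near $C$, with $d\tau=0$ on $J(TC)$. After adding a large multiple of $\operatorname{dist}(\cdot,C)^2$, we may assume that $\tau$ is strictly plurisubharmonic near $C'=G(\{2\le|y|\le4\})$.

Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. Define $\rho_0=\chi\circ\tau$ near $C'$, and $\rho_0=0$ near $G(\{|y|\ge4\})$. These definitions agree near the intersection of the two compact sets, where $\tau=-1$.

They give a smooth plurisubharmonic function $\rho_0\geq0$ near $B'$. It vanishes on $B$, and it is positive and strictly plurisubharmonic at the points of $B'\setminus B$. Also, $d^c\rho_0$ pulls back to zero on $B'\setminus B$.

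Since $B'$ is polynomially convex, there is a smooth plurisubharmonic $\rho\ge0$ on $\mathbb C^m$ with zero set $B'$ that is strictly plurisubharmonic off $B'$ [St, Theorem 1.3.8]. Note that $d\rho=0$ on $B'$. Let $\beta\geq0$ be a cutoff with compact support in the domain of $\rho_0$, equal to $1$ near $B'$. For a large constant $T$, the function $\varphi_1=\beta\rho_0+T\rho$ has the first two properties.

Choose $R$ with $B'\subset\{|z|<R\}$. Let $\eta\ge0$ be a compactly supported cutoff equal to $1$ near $\{|z|\le R+1\}$. Let $\kappa$ be smooth and convex, with $\kappa=0$ on $(-\infty,R^2]$, $\kappa'>0$ on $(R^2,\infty)$, and $\kappa'=1$ on $[(R+1)^2,\infty)$. For small $\varepsilon>0$, the function $\varphi=\varepsilon\eta\varphi_1+\kappa(|z|^2)$ has all three properties. ∎

### Step 4. Lagrangian discs with conical points

The form $\omega=dd^c\varphi$ is Kähler on $\mathbb C^m\setminus B$.

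A *formal Lagrangian structure* on an embedding $e$ is a homotopy of injective bundle maps covering $e$, from $de$ to a map with Lagrangian image. Formal Legendrian structures are defined in the same way. We use two $h$-principles. The definition of a loose Legendrian is not needed, since the first supplies what the second requires.

**(M)** (Murphy [Mu]; see [CE2, Theorem 2.6(a)].) *In a contact manifold of dimension at least $5$, every formal Legendrian embedding is formally isotopic to a loose Legendrian embedding.*

**(EM)** (Eliashberg–Murphy [EM, Theorem 2.2].) *Let $Y$ be a symplectic $2m$-manifold with a negative Liouville end, where $m\ge3$. Let $e:L\to Y$ be a proper embedding of a connected $m$-manifold which, in the negative end, is a cylinder over a connected loose Legendrian. Assume that:*

* *$e$ has a formal Lagrangian structure that is a constant homotopy outside a compact set;*
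* *$Y\setminus e(L)$ contains arbitrarily large symplectic balls;*
* *the class of the symplectic form in $H^2(Y\setminus Q,e(L)\setminus Q;\mathbb R)$ vanishes for some large compact set $Q$.*

*Then $e$ is isotopic, with compact support, to a Lagrangian embedding.*

This is the case of their theorem in which the prescribed action class is zero.

**Lemma 8.** *The map $G$ can be changed on a compact subset of $\{|y|<3\}$ so that it remains continuous and injective, and:*

* *$G$ is a smooth $\omega$-Lagrangian embedding on $\{0<|y|<3\}$;*
* *near the centre of each $m$-simplex $\sigma$, we have $G(y)=p_\sigma+|y|\Lambda_\sigma(y/|y|)$, where $\Lambda_\sigma:S^{m-1}\to S^{2m-1}$ is a Legendrian embedding;*
* *$\varphi-|z|^2$ is constant near each $p_\sigma$.*

*Proof.* Apply a compactly supported diffeomorphism of the connected open set $\mathbb C^m\setminus B'$ to arrange that $G(y)=p_\sigma+y$ near each centre. Here the $p_\sigma$ are distinct points outside the ball in Lemma 7.

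We treat one simplex $\sigma$ at a time. Let $L=\{0<|y|<3\}\subset\sigma$ and $Y=\mathbb C^m\setminus G(M\setminus L)$. Then $Y$ is open and $G|_L$ is a proper embedding into $Y$. A punctured ball about $p_\sigma$ is a negative Liouville end $(-\infty,0]\times S^{2m-1}$. In this end, $G|_L$ is the cylinder over the standard sphere $S^{m-1}$.

On $\{2\le|y|<3\}$ the embedding is Lagrangian, so it has the constant formal Lagrangian structure. Formal structures are sections of a fibre bundle, and $L$ deformation retracts onto this collar. Hence the structure extends to $L$.

On the negative end, we may deform the extension to the cylinder over a formal Legendrian structure on $S^{m-1}\subset S^{2m-1}$. To see this, work at one point and evaluate linear maps on the radial vector. This fibres both the space of injective maps and the space of Lagrangian injective maps over $\mathbb C^m\setminus\{0\}$. The fibres over the radial vector are homotopy equivalent to the spaces of injective maps and of Legendrian maps $T_xS^{m-1}\to T_xS^{2m-1}$, respectively. So the inclusion of formal Legendrian structures into formal Lagrangian structures is a fibrewise weak homotopy equivalence, which gives the deformation.

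By (M), there is a formal Legendrian isotopy $\Lambda_s$ from this formal sphere, at $s=1$, to a loose Legendrian embedding, at $s=0$. Replace the cylinder by the embedding
$$(r,x)\mapsto(r,\Lambda_{s(r)}(x)),$$
where $s(r)=1$ near $r=0$ and $s(r)=0$ for $r\le-1$. Its differential is linearly homotopic, through injective maps, to $\mathrm{id}\oplus d\Lambda_{s(r)}$. The formal Legendrian structures then deform it to a Lagrangian map. The modified embedding of $L$ thus has a formal Lagrangian structure that is constant at both ends.

The other hypotheses of (EM) hold as well. The complement of the image contains the exterior of a ball, where $\omega$ is a constant multiple of the standard form. The primitive $d^c\varphi$ restricts to a closed form on each end of $L$. That form is exact because $S^{m-1}$ is simply connected, so the relative class vanishes.

Apply (EM). The new image of $L$ lies in $Y$, so $G$ remains injective. ∎

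### Step 5. Rational convexity and approximation

Put $X=G(M)$ and $X^*=G(\{0<|y|<3\})$.

**Lemma 9.** *$X$ is rationally convex, and rational functions without poles on $X$ are dense in $C(X)$.*

*Proof.* We adapt the $\bar\partial$-method of Duval and Sibony [DS], adding extra terms at the singular parts of $X$.

*A phase function.* The components of $X^*$ are simply connected and Lagrangian, so $d^c\varphi|_{X^*}=dg$ for a real function $g$. By Lemma 7, we may take $g=0$ near $B$.

Since $X^*$ is totally real, $\varphi+ig$ extends to a smooth function $\psi$ near $X^*$ such that $\bar\partial\psi$ vanishes to infinite order on $X^*$ [HW].

The function $w=\varphi-\operatorname{Re}\psi$ vanishes on $X^*$, and $d^cw$ vanishes on $TX^*$. Hence $dw=0$ along $X^*$. There the Levi form of $w$ equals that of $\varphi$, so the Hessian of $w$ is positive definite on $J(TX^*)$. Near each compact subset of $X^*$ we therefore have, for some $c>0$ and every $j$,
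$$\varphi-\operatorname{Re}\psi\ge c\operatorname{dist}(\cdot,X)^2,\qquad|\bar\partial\psi|\le C_j\operatorname{dist}(\cdot,X)^j.\tag{2}$$

Near $p_\sigma$, write $\varphi=\operatorname{Re}\ell_\sigma+|z-p_\sigma|^2$ with $\ell_\sigma$ complex affine. The form $d^c|z-p_\sigma|^2$ vanishes on a cone over a Legendrian. We may thus choose the imaginary constant in $\ell_\sigma$ so that $g=\operatorname{Im}\ell_\sigma$ on $X^*$ near $p_\sigma$. Put $\ell_0=0$.

*A weight.* Fix $a\notin X$. For small $\delta>0$, the sets
$$U_0=\{\varphi<4\delta\},\qquad U_\sigma=\{|z-p_\sigma|^2<4\delta\}$$
have disjoint closures that miss $a$. Let $\nu$ range over $0$ and the $m$-simplices. Define $u=\varphi-\operatorname{Re}\ell_\nu$ on $U_\nu$, and $u=4\delta$ elsewhere. If $\delta$ is small enough, then
$$\psi=\ell_\nu+u\quad\text{on }X^*\cap U_\nu.\tag{3}$$
Set $\Phi=\varphi+\max(2\delta-u,0)$. This equals $\max(\varphi,\operatorname{Re}\ell_\nu+2\delta)$ on $U_\nu$, and equals $\varphi$ where $u\geq2\delta$. So $\Phi$ is plurisubharmonic and locally Lipschitz.

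*Almost holomorphic functions.* Choose smooth cutoffs with values in $[0,1]$ as follows. The function $\beta_\nu$ has compact support in $U_\nu$ and equals $1$ on $U_\nu\cap\{u\le3\delta\}$. The function $\beta$ equals $1$ near the compact set $X\cap\{u\ge\delta\}\subset X^*$. Its compact support misses $a$ and lies in a neighbourhood of that set where (2) holds. Put
$$s_k=\beta e^{k\psi}+\sum_\nu\beta_\nu e^{k(\ell_\nu+2\delta)}.$$
By (3), on $X\cap U_\nu$ we have $s_k=e^{k\ell_\nu}(\beta e^{ku}+\beta_\nu e^{2k\delta})$, so there is no cancellation. Consequently
$$|s_k|\ge e^{k\Phi}\ \text{ on }X,\qquad s_k(a)=0.$$

We claim that
$$\sup|\bar\partial s_k|e^{-k\Phi}=O(k^{-j})\quad\text{for every }j.\tag{4}$$
There are three kinds of terms.

* The term $k\beta e^{k\psi}\bar\partial\psi$ satisfies the bound by (2), since $\Phi\ge\varphi$.
* On the compact set $\operatorname{supp}d\beta$ we have $\operatorname{Re}\psi<\Phi$. Off $X$ this follows from (2), and on $X$ it follows from $u<\delta$. So the term containing $\bar\partial\beta$ is exponentially small.
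* On $\operatorname{supp}d\beta_\nu$ we have $\operatorname{Re}\ell_\nu+2\delta\le\Phi-\delta$. So these terms are exponentially small too.

This proves (4).

Near $a$, the function $\Phi=\varphi$ is strictly plurisubharmonic. Its Levi polynomial gives a holomorphic quadratic $h$ with $\operatorname{Re}h(a)=\Phi(a)$ and $\operatorname{Re}h\le\Phi-c'|z-a|^2$ near $a$, where $c'>0$. Let $t_k=\beta_ae^{kh}$, where $\beta_a$ equals $1$ near $a$ and has small support disjoint from $X$. Then $t_k$ also satisfies (4), vanishes on $X$, and has $|t_k(a)|=e^{k\Phi(a)}$.

*Correction.* Let $s$ be $s_k$ or $t_k$. Hörmander's theorem [Hö, Theorem 4.4.2] gives a solution of $\bar\partial v=\bar\partial s$ with
$$\int|v|^2e^{-2k\Phi}(1+|z|^2)^{-2}\le\int|\bar\partial s|^2e^{-2k\Phi}.$$
On the ball $D$ of radius $1/k$ about $z$, we have the standard estimate [HW]
$$|v(z)|\le C\Big(k^m\|v\|_{L^2(D)}+k^{-1}\sup_D|\bar\partial v|\Big).$$
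For $z$ in a compact set, the oscillation of $k\Phi$ on $D$ is uniformly bounded. Thus (4) gives $ve^{-k\Phi}\to0$ uniformly on $X\cup\{a\}$.

Subtracting these solutions from $s_k$ and $t_k$, we obtain entire functions $S_k$ and $T_k$. For large $k$,
$$|S_k|\ge\tfrac12e^{k\Phi}\quad\text{and}\quad T_k=o(e^{k\Phi})\quad\text{on }X,$$
while $S_k(a)/T_k(a)\to0$. Hence, for large $k$, the entire function
$$S_k-\frac{S_k(a)}{T_k(a)}\,T_k$$
vanishes at $a$ and has no zero on $X$. The same is true of its Taylor polynomials at $a$ of high degree. So $X$ is rationally convex.

*Approximation.* We use the theorem of O'Farrell, Preskenis and Walsh [OPW]:

*Let $X$ be a holomorphically convex compact set, and let $X_0\subset X$ be closed, with $X\setminus X_0$ a totally real submanifold of $\mathbb C^m\setminus X_0$. A function in $C(X)$ is a uniform limit of functions holomorphic near $X$ whenever its restriction to $X_0$ is a uniform limit on $X_0$ of such functions.*

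Rationally convex sets are holomorphically convex. Take $X_0=X\setminus X^*$, which is the union of $B$ and finitely many points. Polynomials are dense in $C(X_0)$, because they are dense in $C(B)$ and $B$ is polynomially convex. So functions holomorphic near $X$ are dense in $C(X)$. The rational Oka–Weil theorem completes the proof. ∎

### Step 6. A smooth parametrization

It remains to parametrize $X$ by a smooth injective map.

**Lemma 10.** *There is a homeomorphism $H:M\to M$ that preserves every open simplex and for which every $\lambda_v\circ H$ is smooth.*

*Proof.* For each vertex $w$, define a vector field $\xi_w$ on each closed simplex by
$$\xi_w\lambda_v=\lambda_v(\delta_{vw}-\lambda_w).$$
These fields are tangent to all faces and agree on common faces. They therefore define a continuous vector field $\xi_w$ on $M$.

On $O_v=\{\lambda_v>0\}$, the function $\log\lambda_v$ is locally Lipschitz. Its derivative along $\xi_w$ is the continuous function $\delta_{vw}-\lambda_w$. We claim that there is a real $g_v\in C^\infty(O_v)$ with
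$$|g_v-\log\lambda_v|\le1,\qquad|\xi_wg_v-(\delta_{vw}-\lambda_w)|\le\frac1{4m}\quad\text{for all }w.\tag{5}$$

Indeed, let $h$ be a Lipschitz function with compact support in a chart, let $\xi$ be a continuous vector field, and let $\eta_\varepsilon$ be a mollifier. Then
$$\xi(h*\eta_\varepsilon)(x)-((\xi h)*\eta_\varepsilon)(x)=\int(\xi(x)-\xi(x'))\cdot\nabla h(x')\,\eta_\varepsilon(x-x')\,dx'$$
tends to zero uniformly. If $\xi h$ is continuous, it follows that $\xi(h*\eta_\varepsilon)\to\xi h$ uniformly. Split $\log\lambda_v$ by a locally finite partition of unity on $O_v$, and mollify the pieces with summably small errors. This gives (5).

Put $b_v=e^{g_v}$ on $O_v$ and $b_v=0$ elsewhere. By (5), $b_v$ is continuous.

On an open simplex with vertices $v_0,\dots,v_d$, the functions $u_i=\log(\lambda_{v_i}/\lambda_{v_0})$, $1\le i\le d$, are coordinates onto $\mathbb R^d$. In these coordinates $\xi_{v_i}=\partial/\partial u_i$. By (5), the map
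$$u\mapsto(g_{v_i}-g_{v_0})_{i=1}^d$$
differs from the identity by a map that is $\frac12$-Lipschitz for the maximum norm. It is therefore a bijection of $\mathbb R^d$. So sending $x$ to the ray through $(b_{v_0}(x),\dots,b_{v_d}(x))$ is a bijection from the open simplex onto the set of rays in $(0,\infty)^{d+1}$.

Choose smooth unbounded functions $\gamma_k$ on $[0,\infty)$ that vanish on $[0,1/k]$ and have positive derivative on $(1/k,\infty)$. Each function $(t,x)\mapsto\gamma_k(tb_v(x))$ is smooth on $(0,\infty)\times M$. If $\varepsilon_k>0$ decrease fast enough, then $\gamma=\sum\varepsilon_k\gamma_k$ is a smooth homeomorphism of $[0,\infty)$, with $\gamma'>0$ on $(0,\infty)$, and each $\gamma(tb_v(x))$ is smooth in $(t,x)$.

The equation
$$\sum_v\gamma(tb_v(x))=1$$
has a unique solution $t(x)>0$, which is smooth by the implicit function theorem. Define $H$ by
$$\lambda_v(H(x))=\gamma(t(x)b_v(x)).$$
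These functions are smooth, so $H$ is continuous. It preserves each open simplex. It is bijective on each, since $H(x)=x'$ exactly when $(b_v(x))_v$ and $(\gamma^{-1}(\lambda_v(x')))_v$ span the same ray. As $M$ is compact, $H$ is a homeomorphism. ∎

*Proof of Theorem B.* Take $G$ from Lemma 8. In each open $m$-simplex, precompose it with a radial homeomorphism $y\mapsto r(|y|)y/|y|$. Here $r$ is smooth and strictly increasing, with $r(t)=e^{-1/t}$ near $0$ and $r(t)=t$ for $t\ge1$. Near the centre, the map becomes
$$p_\sigma+e^{-1/|y|}\Lambda_\sigma(y/|y|),$$
which is smooth.

Now $G$ is smooth on $M\setminus K$, where the barycentric coordinates provide smooth charts. Near $K$, it is a smooth function of $(\lambda_v)$ by Lemma 5. By Lemma 10, $F=G\circ H$ is smooth on all of $M$. It is injective and has image $X$, so Lemma 9 gives the remaining assertions. ∎
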